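\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{property}[theorem]{Property}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\Omt}{\tilde{\Omega}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand\patrascu{P\v{a}tra\c{s}cu}

\title{Tight lower bounds for compact routing in graphs of degree three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Consider labeled routing in an unweighted graph with $n$ vertices and maximum degree $3$. Such a graph is described by $O(\log n)$ bits per vertex, so the classical lower bounds, which recover the graph from the tables, cannot rule out tables of logarithmic size. We give two techniques that force the same information to be stored in many separate parts of the graph. They yield the following bounds on the average table size. The bounds are unconditional, and they hold with unbounded headers and with port numbers chosen by the scheme.
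\begin{itemize}
\item For every integer $k\ge1$, stretch $k$ requires tables or labels of $\Omt(n^{1/(4k)})$ bits. The scheme of Thorup and Zwick [SPAA'01] for general graphs is therefore optimal, up to the constant in the exponent, even for degree $3$. With polylogarithmic tables and labels, the optimal stretch is $\Theta(\log n/\log\log n)$.
\item For every integer $\ell\ge1$, any fixed stretch below $3-2/(\ell+1)$ requires tables of $\Omt(n^{\ell/(2\ell-1)})$ bits when labels are polylogarithmic. This matches the $(3-2/\ell+\eps,2)$-stretch schemes of Roditty and Tov [PODC'15], and determines the optimal table size at every stretch in $(1,3)$ other than the breakpoints $3-2/\ell$. In particular, $n^{2/3}$ is optimal for stretch $2+\eps$. The previous evidence for this was a conjecture on set intersection.
\end{itemize}
Both bounds tolerate a polylogarithmic additive error. Both extend to randomized schemes with bounded expected stretch, the first with a smaller constant in the exponent.
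\end{abstract}

\section{Introduction}

A \emph{spanner} approximates the distances of a graph with few edges, a \emph{distance oracle} does so with a small data structure, and a \emph{compact routing scheme} does so with a small table at each vertex. In a \emph{labeled} routing scheme every vertex also gets a label. A message carries the label of its destination, and each vertex that receives it chooses the next edge by consulting its own table. The scheme has $(\alpha,\beta)$-stretch if every message from $u$ to $v$ travels at most $\alpha\cdot d(u,v)+\beta$. When $\beta=0$ we say that it has stretch $\alpha$.

The tradeoff between stretch and table size was first studied by Peleg and Upfal~\cite{PU}. Thorup and Zwick~\cite{TZ01} obtained stretch $4k-5$ with tables of $\Ot(n^{1/k})$ bits, and Chechik~\cite{Ch} lowered the leading constant. Recently, Chechik, Kadria, Lifshitz and Roditty~\cite{CKLR} reached expected stretch $2k-1$ with the same average table size. For small stretch in unweighted graphs, Roditty and Tov~\cite{RT} improved on Abraham and Gavoille~\cite{AG} and obtained $(2+\eps,1)$-stretch with tables of $\Ot(n^{2/3})$ bits. More generally, they obtained $(3-2/\ell+\eps,2)$-stretch with tables of $\Ot(n^{\ell/(2\ell-1)})$ bits.

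The lower bounds that accompany these schemes~\cite{PU,GG,TZ01,AGM,Zi} rely on vertices of high degree. They show that the tables must describe the edges of the graph, or their port numbers. Subdividing edges carries such bounds over to sparse graphs (see Elkin and Pettie~\cite{EP}), but only for the largest table, and the vertices of high degree remain. There are also strong bounds for routes that are close to shortest: for shortest paths in graphs of bounded degree~\cite{GP}, for stretch below $2$~\cite{FG}, and for purely additive stretch~\cite{GS}. For bounded degree and stretch $2$ or more, we know of no polynomial lower bound. Agarwal, Godfrey and Har-Peled~\cite{AGH} point out this gap for sparse graphs.

A basic question has thus remained open. Are polynomial tables the price of high degree, or the price of routing itself? A graph of degree $3$ is its own spanner. It also has a linear-size distance oracle with stretch $3$ and query time about $\sqrt n$~\cite{AGH}. Could it have a routing scheme with constant stretch and polylogarithmic tables?

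The available evidence comes from distance oracles. \patrascu\ and Roditty~\cite{PR} and \patrascu, Roditty and Thorup~\cite{PRT} proved bounds for constant-time oracles in sparse graphs, assuming that set intersection is hard. Roditty and Tov appeal to these bounds for the optimality of $n^{2/3}$. The recent and unexpected set intersection data structure of Alman and Vassilevska Williams~\cite{AV} is a reason to look for proofs that need no such assumption. Unconditionally, Sommer, Verbin and Yu~\cite{SVY} showed that an oracle for sparse graphs with stretch $\alpha$ and query time $t$ needs $n^{1+\Omega(1/(\alpha t))}$ space. A message with stretch $\alpha$ can read at least about $\alpha$ tables, so this approach points to an exponent of order $1/\alpha^2$, far from the upper bound.

In this paper we show that bounded degree does not help. Stretch $\alpha$ requires tables of $n^{\Omega(1/\alpha)}$ bits on average, already in unweighted graphs of maximum degree $3$. This holds even if the labels are as long as the tables. For stretch below $3$ and short labels we obtain the exact exponent, and it is the exponent of Roditty and Tov. Table~\ref{T-1} lists the bounds. For stretch $3$ or more we do not determine the constant in the exponent.

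\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|c|c|c|}
\hline
Reference & Graphs & Stretch & Table size\\
\hline\hline
Roditty and Tov~\cite{RT} & Unweighted & $(2+\eps,1)$ & $\Ot(n^{2/3})$\\
\hline
Roditty and Tov~\cite{RT} & Unweighted & $(3-2/\ell+\eps,2)$ & $\Ot(n^{\ell/(2\ell-1)})$\\
\hline
Thorup and Zwick~\cite{TZ01} & Weighted & $4k-5$ & $\Ot(n^{1/k})$\\
\hline
Chechik et al.~\cite{CKLR} & Weighted & $2k-1$, expected & $\Ot(n^{1/k})$ on average\\
\hline\hline
{\bf Theorem~\ref{T-small}} & Degree $3$ & below $7/3$ & $\Omt(n^{2/3})$\\
\hline
{\bf Theorem~\ref{T-small}} & Degree $3$ & below $3-2/(\ell+1)$ & $\Omt(n^{\ell/(2\ell-1)})$\\
\hline
{\bf Theorem~\ref{T-general}} & Degree $3$ & $k$ & $\Omt(n^{1/(4k)})$\\
\hline
{\bf Theorem~\ref{T-general}} & Degree $3$ & $k$, expected & $\Omt(n^{1/(16k)})$\\
\hline
\end{tabular}
\caption{Known schemes and the new lower bounds, for fixed $k,\ell,\eps$ and polylogarithmic labels. The lower bounds apply to the average table size and allow a polylogarithmic additive error.}\label{T-1}
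\end{table}

Roditty and Tov asked whether an oracle of size $s$ can always be matched by a routing scheme with the same stretch and tables of size $O(s/n)$. Together with the oracle of~\cite{AGH}, our bounds give a negative answer for graphs of degree $3$ and oracles with sublinear query time.

A bound that exceeds the description length of the graph must show that something is stored many times. Our first technique cuts the graph into $q$ slices and proves that each slice, on its own, has to describe one and the same set of random edges. The difficulty is that a message can leave any given slice and read tables elsewhere. We therefore build a graph that can be sliced in $b$ different directions, so that a short route leaves its slice in only a few of them. Each hard pair has both endpoints in one slice, while the short path between them leaves that slice. The labels then count as part of the memory of the slice, and do not reveal the direction.

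Our second technique replaces the slices by cosets of subspaces in general position. The dimensions are chosen so that a coset is just large enough to contain all the wrong turns that a message can afford. This is what makes the bound tight.

Several ingredients come from earlier work. Decoding from a small part of the memory is the idea behind cell sampling~\cite{PTW}. Sharing one dense structure among many parts of a sparse graph appears in the distance labeling bounds of Gavoille, Peleg, P\'erenn\`es and Raz~\cite{GPPR}. Long subdivided edges, and destinations with more attachments than a label can list, are used by Gavoille and Sommer~\cite{GS}. The layered shape of our second construction is modeled on the conditional bound of~\cite{PRT}. What is new is a geometry that confines the tables read by an adaptive message to a small part of the graph.

Section~\ref{S-prelim} fixes the model and gives two simple tools. Section~\ref{S-tech} develops the two techniques. Section~\ref{S-small} applies the second to stretch below $3$, and Section~\ref{S-general} applies the first to arbitrary stretch.

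\section{Preliminaries}\label{S-prelim}

Let $\mathcal G_n$ be the class of connected unweighted graphs of maximum degree $3$ whose vertices are named $1,\dots,n$. We write $[q]=\{1,\dots,q\}$ and $\nu=\lceil\log_2 n\rceil$. Sizes are in bits, and all size bounds are assumed to be at least $1$.

Given $G\in\mathcal G_n$, a routing scheme chooses a table and a label for each vertex, and numbers the ports of each vertex. Messages are forwarded by a rule that is the same for all graphs in $\mathcal G_n$. The rule sees the name and table of the current vertex, the port of arrival, the header, and the name and label of the destination. It returns a port and a new header. We put no limit on the header or on the computation, so a message may remember every table that it has seen. A message is delivered as soon as it is at its destination. Lower bounds in this model also apply to the fixed port model.

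A \emph{randomized} scheme may use a random string $\omega$, independent of $G$, both in the preprocessing and in the forwarding rule. It has \emph{expected} $(\alpha,\beta)$-stretch if, for every $G$ and every $u,v$, the expected length of the route is at most $\alpha\cdot d(u,v)+\beta$. The average table size is at most $S$ if, for every $G$, the expected total length of the tables is at most $Sn$.

A string of $x$ bits has a self-delimiting encoding of $2x+2$ bits. The \emph{record} of a vertex consists of this encoding of its table, and of $3$ bits that give the port of each neighbor, with the neighbors sorted by name.

We describe our graphs through a \emph{skeleton} $H$, which is a multigraph with integer edge lengths of at least $4$. Its vertices are called \emph{nodes}. The \emph{expansion} of $H$ replaces each node of degree $d$ by a balanced binary tree with $d$ leaves, one for each incident edge end. It replaces each edge by a path of the given length between the two corresponding leaves. A message between two nodes means a message between the roots of their trees. In our random skeletons only the endpoints of certain edges are random. The nodes, the degrees and the lengths are fixed, and so are the names of all vertices of the expansion.

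The \emph{trace} of a route is the walk in $H$ formed by the edges whose paths the route crosses from end to end. The \emph{territory} of a set $R$ of nodes consists of their trees and of the interiors of the paths of all edges incident to $R$. The following facts are immediate.

\begin{property}\label{P-exp}
Let $G$ be the expansion of $H$, and suppose that $G$ has $n$ vertices.
\begin{enumerate}
\item $G$ has maximum degree $3$, and $n$ is at most $4|E(H)|$ plus the total length of $H$.
\item If a walk in $H$ has $h$ nodes and length $x$, then its ends are at distance at most $x+2h\nu$ in $G$.
\item Every route is at least as long as its trace.
\item Fix a set $R$ of nodes and the edges incident to $R$, with their leaves. Consider a message that starts at a node of $R$. Until its trace first leaves $R$, its route is determined by $\omega$, by the name and label of its destination, and by the records in the territory of $R$.
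\end{enumerate}
\end{property}

The next lemma says that a short string cannot predict many values of random permutations. It is a standard type of estimate (compare Russo and Zou~\cite{RZ}), and we include the proof.

\begin{lemma}[Lists]\label{L-lists}
Consider independent uniformly random bijections between finite sets. A \emph{test} is a pair $\tau=(\pi,a)$, where $\pi$ is one of the bijections and $a$ is in its domain. Fix $m$ distinct tests. Let $\xi$ be a random variable that is independent of the bijections. Let $M$ be a random string that, for each value of $\xi$, ranges over a prefix-free set. Suppose that $(M,\xi)$ determines, for each of the tests, a subset $A_\tau$ of the range of $\pi$. Let
$$Z=\bigl|\{\tau=(\pi,a): \pi(a)\in A_\tau\}\bigr|,\qquad \bar Z=\sum_{\tau=(\pi,a)}\frac{|A_\tau|}{|\mathrm{range}(\pi)|}.$$
Then $\E[Z-\bar Z]\le\sqrt{2m\,\E|M|}$.
\end{lemma}
\begin{proof}
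By concavity of the square root we may fix $\xi$. First take fixed sets $A_\tau$, so that $\bar Z$ is the mean of $Z$. Expose the tested values one at a time. Two possible outcomes of the next value are coupled by exchanging them in the range of that bijection. This leaves the earlier values unchanged, and changes $Z$ by at most $2$. Each increment of the Doob martingale therefore lies in an interval of length $2$. Hoeffding's lemma gives $\E\,e^{\theta(Z-\bar Z)}\le e^{\theta^2m/2}$ for every $\theta>0$.

Now let the sets depend on $M$. Summing the last bound over the possible strings and using Kraft's inequality, we get $\E\bigl[2^{-|M|}e^{\theta(Z-\bar Z)}\bigr]\le e^{\theta^2m/2}$. By Jensen's inequality, $\theta\,\E[Z-\bar Z]\le \E|M|+\theta^2m/2$. Optimizing over $\theta$ completes the proof.
\end{proof}

\section{Two lower bound techniques}\label{S-tech}

Each technique is stated as a lemma about schemes that deliver messages between nearby vertices within a given length. The first lemma allows long labels and applies to every stretch.

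\begin{lemma}[Slices]\label{L-slices}
Let $b>t\ge1$ and $L\ge4$ be integers, let $p\le1$, and suppose that $\delta=p-(t+\frac12)/b$ is positive. Consider a randomized scheme for $\mathcal G_n$ in which the average size of a table and a label together is at most $S$. Suppose that whenever $d(u,v)\le 4L+8\nu$, the message from $u$ to $v$ is delivered on a route shorter than $2(t+1)L$ with probability at least $p$. Then
$$S=\Omega\!\left(\frac{\delta^2\,(n/L)^{1/(b+t-1)}}{b^{3/2}L}\right),$$
where the implied constant is absolute.
\end{lemma}
\begin{proof}
$\;$\\
{\bf Construction:} Let $q$ be the largest integer with $16b^2(3b)^tLq^{b+t-1}\le n$. Since $b+t-1\ge2t$, we have $q+1=\Omega((n/L)^{1/(b+t-1)}/\sqrt b)$. If $q<2$ the lemma follows from $S\ge1$, so assume that $q\ge2$. Put $Y=\lfloor n/(8bLq^b)\rfloor$ and $P=q^bY$. Then
\begin{equation}\label{E-Y}
Y\ge 2b(3b)^tq^{t-1}\qquad\text{and}\qquad 8bLP\le n\le16bLP.
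\end{equation}

A \emph{line of direction $i$} in $[q]^b$ is a set of $q$ vectors that agree outside coordinate $i$. The skeleton has a \emph{point} $(x,y)$ for every $x\in[q]^b$ and $y\in[Y]$, and a \emph{hub} $(Q,y)$ for every line $Q$ and $y\in[Y]$. The direction of a hub is that of its line. There are three kinds of edges.
\begin{itemize}
\item A \emph{spoke} of length $L$ joins $(x,y)$ to $(Q,y)$ whenever $x\in Q$.
\item For every line $Q$ and $c\in[q]$, choose an independent uniformly random permutation $\pi_{Q,c}$ of $[Y]$. A \emph{link} of length $2L$ joins $(Q,y)$ to $(Q,\pi_{Q,c}(y))$, for every $y$. It uses the $c$th outgoing leaf of the first hub and the $c$th incoming leaf of the second.
\item \emph{Chain edges} of length $2(t+1)L$ join consecutive points in some fixed order. They only serve to make the graph connected.
\end{itemize}
There are $bP$ spokes, $bP$ links and $P-1$ chain edges. By Property~\ref{P-exp} the expansion has at most $5bLP+10bP\le8bLP$ vertices. We lengthen one chain edge so that it has exactly $n$.

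For $x\in Q$, the points $(x,y)$ and $(x,\pi_{Q,c}(y))$ form a \emph{hard pair}. They are joined by a spoke, a link and a spoke, so their distance is at most $4L+8\nu$.

Call a walk in the skeleton \emph{cheap} if it uses no chain edge and makes at most $t$ visits to hubs, counted with repetition. A walk between two points that has $h$ hub visits and no chain edge has length $2hL$. Hence the message of a hard pair is delivered with a cheap trace with probability at least $p$.

\begin{claim}\label{C-reach}
For every point $u=(x,y)$, at most $Y/(2b)$ points of the form $(x,y')$ can be reached from $u$ by a cheap walk.
\end{claim}
\begin{proof}
The first hub can be chosen in $b$ ways. Each later hub can be chosen in at most $2q$ ways through a link and $bq$ ways through a point. The last hub determines $y'$. The number of such points is therefore at most $1+\sum_{h=1}^t b((b+2)q)^{h-1}\le(3b)^tq^{t-1}$, and the claim follows from~\eqref{E-Y}.
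\end{proof}

{\bf Lists:} For a point $u=(x,y)$ and a direction $i$, we define a list $A_i(u)\subseteq[Y]$. Follow the message from $u$ to $(x,y')$ for as long as its trace is cheap. Put $y'$ in $A_i(u)$ if, during this time, the message is delivered or its trace visits a hub of direction $i$.

A cheap walk visits hubs of at most $t$ directions. With Claim~\ref{C-reach} this gives, for every outcome of the construction,
\begin{equation}\label{E-null}
\sum_{i=1}^b|A_i(u)|\le\bigl(t+\tfrac12\bigr)Y.
\end{equation}

For $i\in[b]$ and $s\in[q]$, the \emph{slice} $R_{i,s}$ consists of the points with $x_i=s$ and of the hubs whose lines are contained in $\{x:x_i=s\}$. The only edges that leave it are chain edges and spokes to hubs of direction $i$. Let $\xi_i$ consist of $\omega$ and of the permutations of all lines whose direction is not $i$. It determines all edges incident to $R_{i,s}$. Let $M_{i,s}$ list, in a fixed order, the records and the encoded labels of the vertices in the territory of $R_{i,s}$.

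If $u=(x,y)$ is in $R_{i,s}$, then so is every point $(x,y')$, and its label appears in $M_{i,s}$. By Property~\ref{P-exp}(4), the pair $(M_{i,s},\xi_i)$ determines $A_i(u)$ for every point $u$ of $R_{i,s}$.

{\bf Counting:} Fix $i$ and $s$. We apply Lemma~\ref{L-lists} to the permutations of the lines of direction $i$, which are independent of $\xi_i$. The tests are all pairs $(\pi_{Q,c},y)$ with $Q$ of direction $i$, so there are $q^{b-1}\cdot q\cdot Y=P$ of them. The line $Q$ contains exactly one vector $x$ with $x_i=s$, and we give the test $(\pi_{Q,c},y)$ the list $A_i((x,y))$. Denote the two quantities of Lemma~\ref{L-lists} by $Z_{i,s}$ and $\bar Z_{i,s}$.

A test succeeds whenever the message of its hard pair is delivered with a cheap trace, so $\E Z_{i,s}\ge pP$. For each $i$, every point lies in one slice and supplies the list of $q$ tests. By~\eqref{E-null},
$$\sum_{i,s}\bar Z_{i,s}=\sum_u\sum_i \frac{q\,|A_i(u)|}{Y}\le\bigl(t+\tfrac12\bigr)qP.$$
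The average of $\E[Z_{i,s}-\bar Z_{i,s}]$ over the $bq$ pairs $(i,s)$ is thus at least $\delta P$.

All records and encoded labels together have expected length at most $(2S+7)n\le9Sn$. For fixed $i$, a vertex lies in the territories of at most two slices. Hence the average of $\E|M_{i,s}|$ is at most $18Sn/q$. Lemma~\ref{L-lists} and concavity give
$$\delta P\le\sqrt{36\,PSn/q}.$$
Since $n\le16bLP$, we get $S\ge\delta^2q/(576\,bL)$, as required.
\end{proof}

The second lemma deals with stretch below $3$. In this range a message cannot cross the graph and come back, which allows a construction with no loss in the exponent.

\begin{lemma}[Cosets]\label{L-cosets}
Fix an integer $\ell\ge1$ and a real $0<p\le1$, and let $L\ge4$ be an integer. Consider a randomized scheme for $\mathcal G_n$ with labels of at most $\lambda$ bits and average table size at most $S$. Suppose that whenever $d(u,v)\le(\ell+1)L+2(\ell+2)\nu$, the message from $u$ to $v$ is delivered on a route shorter than $(3\ell+1)L$ with probability at least $p$. Then
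$$S=\Omega\!\left(\frac{n^{\ell/(2\ell-1)}}{\lambda^{2\ell+1}L^2}\right),$$
where the implied constant depends only on $\ell$ and $p$.
\end{lemma}
\begin{proof}
$\;$\\
{\bf Construction:} Let $b=\lceil1024(\lambda+\ell)/p^2\rceil$ and $K=\lceil\ell(2b)^\ell/p\rceil$. Let $q$ be the largest prime with $8\ell bLKq^{2\ell-1}\le n$. If there is no such prime, or if $q<b\ell$, then $n=O(\lambda^{3\ell}L)$ and the lemma follows from $S\ge1$. So assume that $q\ge b\ell$, and put $P=Kq^{2\ell-1}$. By Bertrand's postulate, $n=O(bLP)$.

Let $X=\F_q^{2\ell-1}$. Choose $b\ell$ distinct vectors $\gamma_{j,r}$, for $j\in[b]$ and $r\in[\ell]$, of the form $(1,a,a^2,\dots,a^{2\ell-2})$ with $a\in\F_q$. (For $\ell=1$, all of them are taken to be $(1)$.) Any $2\ell-1$ of them are linearly independent. We call $j$ a \emph{color}, and let $U_j^r$ be the span of $\gamma_{j,1},\dots,\gamma_{j,r}$, with $U_j^0=\{0\}$.

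The skeleton has layers $0,\dots,\ell+1$. Layer $0$ is the set $X\times[K]$ of \emph{sources}, and layer $\ell+1$ is a set of $P$ \emph{destinations}. For each color $j$, the sources are partitioned into \emph{blocks} $C\times\{\kappa\}$, where $C$ is a coset of $U_j^\ell$ and $\kappa\in[K]$. Fix an origin in each coset. A source then has a \emph{word} $(x_1,\dots,x_\ell)$ in its block, namely its coordinates in the basis $\gamma_{j,1},\dots,\gamma_{j,\ell}$.

Each block of color $j$ has its own copy of the following butterfly network, whose nodes are said to have color $j$.
\begin{itemize}
\item For $r\in[\ell]$, the nodes of layer $r$ are the words $(y_1,\dots,y_{r-1},*,x_{r+1},\dots,x_\ell)$, with entries in $\F_q$ and a star in position $r$.
\item The block has $q^\ell$ \emph{slots}, which are the words $(y_1,\dots,y_\ell)$. We regard them as lying in layer $\ell+1$.
\item Two words of the block in consecutive layers are joined by an edge of length $L$ if they agree in every position where neither has a star.
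\end{itemize}
Each color has $P$ slots. For each color $j$, choose an independent uniformly random bijection $\sigma_j$ from its slots to the destinations, and identify the slot $s$ with the destination $\sigma_j(s)$. The edge of $s$ uses the $j$th leaf of that destination.

Finally, join consecutive sources, in some fixed order, by chain edges of length $(3\ell+1)L$. There are $(\ell+1)bP$ other edges, so the expansion has at most $8\ell bLP\le n$ vertices. We lengthen one chain edge so that it has exactly $n$.

A \emph{hard triple} $(i,u,s)$ consists of a color $i$, a source $u$, and a slot $s$ in the block of color $i$ that contains $u$. A path of $\ell+1$ edges joins $u$ to $\sigma_i(s)$, so the hypothesis of the lemma applies to this pair.

A step of a walk is \emph{backward} if it goes to a lower layer. Call a walk \emph{cheap} if it uses no chain edge and has at most $\ell-1$ backward steps. A walk from a source to a destination with $r$ backward steps and no chain edge has length $(\ell+1+2r)L$. Hence the message of a hard triple is delivered with a cheap trace with probability at least $p$.

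An \emph{excursion} is a walk inside one block from a source to a source, or from a destination to a destination, that meets no other source or destination. Its \emph{depth} is the largest distance, in layers, that it reaches from its starting layer. An excursion of depth $r$ has at least $r$ backward steps. If it starts at a source it preserves $x_{r+1},\dots,x_\ell$, and if it starts at a destination it preserves $y_1,\dots,y_{\ell-r}$. Given its start and its color, it therefore has at most $q^r$ possible ends.

We say that a message from a source \emph{tries} color $i$ if its trace reaches a node of color $i$, and the part of the trace before the first such node is a cheap walk that ends at a source. Between two tries the trace makes a backward step, so a message tries at most $\ell$ colors.

\begin{claim}\label{C-try}
For a uniformly random hard triple $(i,u,s)$, the message from $u$ to $\sigma_i(s)$ tries color $i$ with probability at least $p/2$.
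\end{claim}
\begin{proof}
Fix $i$ and $u$. Let $D$ be the set of destinations at which a cheap walk from $u$ can end, if it visits a destination before it visits any node of color $i$. If $\sigma_i(s)\notin D$ and the message is delivered with a cheap trace, then the trace first enters color $i$ from a source, so the message tries color $i$. It suffices to show that $\Pr[\sigma_i(s)\in D]\le p/2$.

A cheap walk cannot return from a destination to a source. Hence a cheap walk from $u$ to a destination consists of excursions from sources, one crossing of a block, and excursions from destinations. The depths of the excursions sum to at most $\ell-1$. There are at most $2^{\ell-1}$ sequences of depths, $\ell$ positions for the crossing, and $b^\ell$ sequences of colors. Given these, the crossing has $q^\ell$ possible ends and the excursions contribute a factor of at most $q^{\ell-1}$. Thus
$$|D|\le\ell\,2^{\ell-1}b^\ell q^{2\ell-1}\le pP/2.$$

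Let $g$ be a uniformly random permutation of the blocks of color $i$, which acts on slots by keeping their words. Replacing $\sigma_i$ by $\sigma_i\circ g$ does not change the distribution of the graph. It also does not change $D$. Indeed, the walks that define $D$ use color $i$ only in excursions from destinations, and all blocks carry the same network. Given $\sigma_1,\dots,\sigma_b$, the destination $\sigma_i(g(s))$ is uniformly distributed, so it lies in $D$ with probability at most $p/2$.
\end{proof}

{\bf Regions:} A \emph{pattern for $i$} is a vector $\rho=(\rho_j)_{j\ne i}$ of nonnegative integers with sum $\ell-1$. There are at most $b^{\ell-1}$ patterns for $i$. Suppose that a message tries color $i$. The part of its trace before the try consists of excursions from sources. Let $\rho_j$ be the largest depth of such an excursion of color $j$, or $0$ if there is none. These numbers sum to at most $\ell-1$. Increase the entry of the smallest color other than $i$ until the sum is $\ell-1$, and call the result the \emph{pattern of the try}.

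For a pattern $\rho$ for $i$, let $W_\rho=\sum_{j\ne i}U_j^{\rho_j}$. The $\ell-1$ vectors that span $W_\rho$ and the $\ell$ vectors that span $U_i^\ell$ are linearly independent, so
\begin{equation}\label{E-direct}
X=W_\rho\oplus U_i^\ell.
\end{equation}
A node of color $j$ in layer $r$ \emph{lies above} the sources from which it is reached by forward steps. These sources form a coset of $U_j^r$ in one of the $K$ copies of $X$. For $w\in X$, the \emph{region} $R(\rho,w)$ consists of the sources in $(w+W_\rho)\times[K]$ and, for each $j\ne i$, the nodes of color $j$ in layers $1,\dots,\rho_j$ that lie above them. Regions have the following properties.
\begin{enumerate}
\item[(a)] A region contains exactly one source of each block of color $i$, by~\eqref{E-direct}. If $w$ is uniformly random, this source is uniformly distributed in its block.
\item[(b)] If $w$ is uniformly random, each node lies in $R(\rho,w)$ with probability at most $q^{-\ell}$. This is because $U_j^r\subseteq W_\rho$ for $r\le\rho_j$, so a node lies in the region of at most one of the $q^\ell$ cosets of $W_\rho$.
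\item[(c)] A region has no node in layers $\ell$ and $\ell+1$, so the edges incident to it do not depend on $\sigma_1,\dots,\sigma_b$.
\item[(d)] If a message from a source of $R(\rho,w)$ tries color $i$ with pattern $\rho$, then its trace stays in $R(\rho,w)$ until that try. This is because an excursion of color $j$ and depth at most $\rho_j$ stays above one coset of $U_j^{\rho_j}$.
\end{enumerate}

{\bf Lists:} For every color $i$ and every pattern $\rho$ for $i$, choose an independent uniformly random $w_{i,\rho}\in X$. Let $\xi$ consist of these vectors and of $\omega$. For a block $B$ of color $i$, let $u_\rho(B)$ be its source in $R(\rho,w_{i,\rho})$. Let $A(B)$ be the set of destinations $v$ such that, for some $\rho$, the message from $u_\rho(B)$ to $v$ tries color $i$ with pattern $\rho$.

Let $M$ list the encoded labels of all destinations, followed by the records in the territory of each chosen region. By (c), (d) and Property~\ref{P-exp}(4), the pair $(M,\xi)$ determines every list $A(B)$. All records together have expected length at most $(2S+5)n\le7Sn$. By (b), a vertex lies in the territory of a given chosen region with probability at most $2q^{-\ell}$. There are at most $b^\ell$ chosen regions, so
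\begin{equation}\label{E-M}
\E|M|\le4\lambda P+14\,b^\ell Sn/q^\ell.
\end{equation}

{\bf Counting:} We apply Lemma~\ref{L-lists} with the $m=bP$ tests $(\sigma_i,s)$, where $s$ is a slot of color $i$. The list of a test is $A(B)$, where $B$ is the block of $s$.

Fix the graph and $\omega$, a block $B$ of color $i$, and a destination $v$. Let $f_\rho$ be the fraction of sources of $B$ whose message to $v$ tries color $i$ with pattern $\rho$. Then $f=\sum_\rho f_\rho\le1$ is the fraction whose message tries color $i$. By (a), the sources $u_\rho(B)$ are independent and uniform in $B$. Hence $v\in A(B)$ with probability $1-\prod_\rho(1-f_\rho)$, which lies between $f/2$ and $f$.

The lower estimate and Claim~\ref{C-try} give $\E Z\ge pm/4$. The upper estimate shows that $\E\bar Z/m$ is at most the probability that a message between a uniformly random source and a uniformly random destination tries a uniformly random color. This probability is at most $\ell/b\le p/8$.

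By Lemma~\ref{L-lists}, $pm/8\le\sqrt{2m\,\E|M|}$, that is, $\E|M|\ge p^2bP/128$. The labels contribute at most $4\lambda P\le p^2bP/256$ to~\eqref{E-M}. Therefore $14\,b^\ell Sn/q^\ell\ge p^2bP/256$. Since $n=O(bLP)$, we get $S=\Omega(q^\ell/(b^\ell L))$.

Finally, $b=O(\lambda)$ and $q^{2\ell-1}=\Omega(n/(\lambda^{\ell+1}L))$. As $\ell/(2\ell-1)\le1$, this gives $q^\ell=\Omega(n^{\ell/(2\ell-1)}/(\lambda^{\ell+1}L))$, and the lemma follows.
\end{proof}

\section{Tight bounds for small stretch}\label{S-small}

We now choose the edge length $L$ in Lemma~\ref{L-cosets} so that it absorbs both the additive error and the depth of the trees.

\paragraph{Stretch below $3-2/(\ell+1)$.}

\begin{theorem}\label{T-small}
Fix an integer $\ell\ge1$ and a real $1\le\alpha<3-2/(\ell+1)$. For every $\beta\ge0$, every routing scheme for $\mathcal G_n$ with expected $(\alpha,\beta)$-stretch and labels of at most $\lambda$ bits has average table size
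$$\Omega\!\left(\frac{n^{\ell/(2\ell-1)}}{\lambda^{2\ell+1}(\beta+\log n)^2}\right).$$
\end{theorem}
\begin{proof}
Let $\eta=3\ell+1-\alpha(\ell+1)$, which is positive. Let $L\ge4$ be the smallest integer with $\eta L/2\ge6(\ell+2)\nu+\beta$, so that $L=O(\beta+\log n)$. If $d(u,v)\le(\ell+1)L+2(\ell+2)\nu$, then the expected length of the route is at most
$$(3\ell+1-\eta)L+6(\ell+2)\nu+\beta\le(3\ell+1-\eta/2)L.$$
By Markov's inequality, the route is shorter than $(3\ell+1)L$ with probability at least $p=\eta/(6\ell+2)$. Lemma~\ref{L-cosets} gives the bound.
\end{proof}

\paragraph{The optimal table size.}
Roditty and Tov~\cite{RT} proved the following. For every fixed integer $\ell>1$ and $\eps>0$, unweighted graphs have a $(3-2/\ell+\eps,2)$-stretch scheme with $O(\log n)$-bit labels and $\Ot(n^{\ell/(2\ell-1)})$ bits at each vertex. For $\ell=1$, full routing tables give the same bound. With Theorem~\ref{T-small}, this shows that the optimal exponent is a step function of the stretch.

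\begin{corollary}\label{C-exact}
Fix $\ell\ge1$ and $3-2/\ell<\alpha<3-2/(\ell+1)$. With polylogarithmic labels, the optimal table size for $(\alpha,2)$-stretch is $\tilde\Theta(n^{\ell/(2\ell-1)})$. This holds for all unweighted graphs and for graphs of maximum degree $3$, and for both the largest and the average table.
\end{corollary}

The case $\ell=2$ of Theorem~\ref{T-small} also shows that the $(2+\eps,1)$-stretch scheme of~\cite{RT} has optimal table size, up to polylogarithmic factors, for every fixed $0<\eps<1/3$.

\section{Bounds for general stretch}\label{S-general}

\paragraph{Stretch $k$.}
In the next theorem $k$ and $\beta$ may grow with $n$.

\begin{theorem}\label{T-general}
Let $k\ge1$ and $\beta\ge0$ be integers. In every routing scheme for $\mathcal G_n$ with $(k,\beta)$-stretch, the average size of a table and a label together is
$$\Omega\!\left(\frac{n^{1/(4k)}}{k^5(\beta+\log n)^{5/4}}\right).$$
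For randomized schemes with expected $(k,\beta)$-stretch, the same bound holds with $n^{1/(16k)}$ in place of $n^{1/(4k)}$. The implied constants are absolute.
\end{theorem}
\begin{proof}
Let $L=8k\nu+\beta+1$. If $d(u,v)\le4L+8\nu$, then $k\cdot d(u,v)+\beta<(4k+1)L$.

For a scheme with $(k,\beta)$-stretch, apply Lemma~\ref{L-slices} with $t=2k$, $b=2k+1$ and $p=1$. The route is shorter than $2(t+1)L=(4k+2)L$, as the lemma requires. We have $\delta=1/(2b)$ and $b+t-1=4k$. Hence $S=\Omega(n^{1/(4k)}/(k^{7/2}L^{5/4}))$, and $L=O(k(\beta+\log n))$ gives the first bound.

For expected stretch, take $t=4k$ and $b=12k$. By Markov's inequality, the route is shorter than $2(t+1)L=2(4k+1)L$ with probability at least $p=1/2$. Now $\delta=1/6-1/(24k)\ge1/8$ and $b+t-1<16k$, and Lemma~\ref{L-slices} gives the second bound.
\end{proof}

Since labels may be as long as tables, Theorem~\ref{T-general} remains true if the source is given the entire table of the destination at no cost. It also shows that, for fixed $k$, an additive error as large as $n^{1/(8k)}$ does not remove the need for polynomial space.

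\paragraph{Polylogarithmic tables.}
For every $k\ge2$, Thorup and Zwick~\cite{TZ01} give a scheme with stretch $4k-5$, tables of $\Ot(n^{1/k})$ bits and labels of $o(k\log^2n)$ bits. So for fixed stretch $\alpha$, the optimal table size in $\mathcal G_n$ is $n^{\Theta(1/\alpha)}$, as in general graphs. The two bounds also meet at the other end of the tradeoff.

\begin{corollary}\label{C-polylog}
With polylogarithmic tables and labels, the optimal stretch for graphs of maximum degree $3$ is $\Theta(\log n/\log\log n)$. The lower bound also holds for expected stretch, and with a polylogarithmic additive error.
\end{corollary}
\begin{proof}
For the upper bound, take $k=\lceil\log n/\log\log n\rceil$ in the scheme of Thorup and Zwick. For the lower bound, suppose that the table size, the label size and $\beta$ are at most $\log^c n$, where $c\ge1$. If $k\le\log n/(C\log\log n)$, then $n^{1/(16k)}\ge(\log n)^{C/16}$. For $C>16(3c+5)$ and large $n$, this contradicts Theorem~\ref{T-general}.
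\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AG} I.~Abraham and C.~Gavoille. On approximate distance labels and routing schemes with affine stretch. In \emph{DISC}, 2011.

\bibitem{AGM} I.~Abraham, C.~Gavoille, and D.~Malkhi. On space-stretch trade-offs: lower bounds. In \emph{SPAA}, 2006.

\bibitem{AGH} R.~Agarwal, P.~B. Godfrey, and S.~Har-Peled. Faster approximate distance queries and compact routing in sparse graphs. arXiv:1201.2703, 2012.

\bibitem{AV} J.~Alman and V.~Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783, 2026.

\bibitem{Ch} S.~Chechik. Compact routing schemes with improved stretch. In \emph{PODC}, 2013.

\bibitem{CKLR} S.~Chechik, A.~Kadria, G.~Lifshitz, and L.~Roditty. Optimal (randomized) compact routing schemes. arXiv:2611.04744, 2026.

\bibitem{EP} M.~Elkin and S.~Pettie. A linear-size logarithmic stretch path-reporting distance oracle for general graphs. arXiv:1506.08392, 2015.

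\bibitem{FG} P.~Fraigniaud and C.~Gavoille. Local memory requirement of universal routing schemes. In \emph{SPAA}, 1996.

\bibitem{GG} C.~Gavoille and M.~Gengler. Space-efficiency for routing schemes of stretch factor three. \emph{J. Parallel Distrib. Comput.}, 61(5), 2001.

\bibitem{GPPR} C.~Gavoille, D.~Peleg, S.~P\'erenn\`es, and R.~Raz. Distance labeling in graphs. \emph{J. Algorithms}, 53(1), 2004.

\bibitem{GP} C.~Gavoille and S.~P\'erenn\`es. Memory requirement for routing in distributed networks. In \emph{PODC}, 1996.

\bibitem{GS} C.~Gavoille and C.~Sommer. Sparse spanners vs.\ compact routing. In \emph{SPAA}, 2011.

\bibitem{PTW} R.~Panigrahy, K.~Talwar, and U.~Wieder. Lower bounds on near neighbor search via metric expansion. In \emph{FOCS}, 2010.

\bibitem{PR} M.~\patrascu\ and L.~Roditty. Distance oracles beyond the Thorup--Zwick bound. \emph{SIAM J. Comput.}, 43(1), 2014.

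\bibitem{PRT} M.~\patrascu, L.~Roditty, and M.~Thorup. A new infinity of distance oracles for sparse graphs. In \emph{FOCS}, 2012.

\bibitem{PU} D.~Peleg and E.~Upfal. A trade-off between space and efficiency for routing tables. \emph{J. ACM}, 36(3), 1989.

\bibitem{RT} L.~Roditty and R.~Tov. New routing techniques and their applications. In \emph{PODC}, 2015. arXiv:1407.6730.

\bibitem{RZ} D.~Russo and J.~Zou. Controlling bias in adaptive data analysis using information theory. In \emph{AISTATS}, 2016.

\bibitem{SVY} C.~Sommer, E.~Verbin, and W.~Yu. Distance oracles for sparse graphs. In \emph{FOCS}, 2009.

\bibitem{TZ01} M.~Thorup and U.~Zwick. Compact routing schemes. In \emph{SPAA}, 2001.

\bibitem{Zi} A.~Zinovyev. Space-stretch tradeoff in routing revisited. In \emph{DISC}, 2022.

\end{thebibliography}

\end{document}
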